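\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\Nm}{\mathcal{N}}
\newcommand{\Av}{\mathop{\mathbb{E}}}
\newcommand{\Kl}{\mathrm{Kl}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fE}{\mathfrak{E}}

\begin{document}

\title{Linnik's problem for multiple Sali\'e sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

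\begin{abstract}
Let $n\geq3$ be odd. The multiple Sali\'e sum $\Kl_n(a;c)$ is the
hyper-Kloosterman sum over $\mathbb{Z}[\zeta_n]$ whose $n$ variables are
twisted by the $n$ powers of the $n$-th power residue symbol. We prove an
asymptotic formula for its sum over the modulus $c$, with an error term that
saves a power over termwise square-root cancellation. The formula holds for
every $a\neq0$ in rank three, and in every odd rank when $a$ is a nonzero
$n$-th power.
\end{abstract}

\maketitle

\section{Introduction}\label{introduction}

Weil's bound is essentially best possible for a single Kloosterman sum, and
Linnik asked for further cancellation as the modulus varies. A power saving was
obtained by Kuznetsov \cite{Ku} from the spectral theory of $\rm GL_2$. The same
theory applies to Kloosterman sums twisted by a residue symbol, where theta
functions may produce a main term (see \cite{GS}, \cite{LP}). In higher rank one
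meets the hyper-Kloosterman sums, and Deligne's bound replaces Weil's. Their
sums over the modulus were studied in rank three by Bump, Friedberg and Goldfeld
\cite{BFG}, and a spectral expansion was found by Buttcane \cite{Bu}. As far as
we know, no power saving over the square-root bound has been proved for such a
sum, twisted or not, with a fixed argument and in rank at least three.

Let $n\geq 3$ be odd, let $F=\mathbb{Q}(\zeta_n)$ have degree $d$ and ring of
integers $\OO$, and put $\psi(x)=e(\mathrm{Tr}_{F/\mathbb{Q}}\,x)$. For nonzero
$a,c\in\OO$ with $(c,na)=1$ we consider
\[
\Kl_n(a;c)=\frac{1}{\N(c)^{(n-1)/2}}
\sum_{\substack{x_1,\dots,x_n\bmod c\\ x_1\cdots x_n\equiv a}}\
\prod_{j=1}^n\Big(\frac{x_j}{c}\Big)_n^{j}\
\psi\Big(\frac{x_1+\dots+x_n}{c}\Big).
\]
For prime $c$ these are the multiple Sali\'e sums of Duke \cite{Du}. One has
$\Kl_n(a;c)\ll\N(c)^{\varepsilon}$, so that the sum over $|c|\leq X$ is
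trivially $O(X^{d+\varepsilon})$.

Let $W$ be a smooth compactly supported function on $F_\infty^\times$, where
$F_\infty=F\otimes\mathbb{R}$. Let $\widehat W$ be its integral for the Haar
measure on $F_\infty$ which gives $\OO$ covolume one. We prove the following.

\begin{theorem}\label{main}
Suppose that $n=3$, or that $a$ is an $n$-th power in $F$. There is
$\delta=\delta(n)>0$ such that
\[
\sum_{(c,na)=1}\Kl_n(a;c)\,W\Big(\frac cX\Big)
=\mathfrak{S}_n(a)\,\widehat W X^d+O(X^{d-\delta}).
\]
Here $\mathfrak{S}_n(a)=0$ if $a$ is not an $n$-th power, and otherwise
\[
\mathfrak{S}_n(a)=n\prod_{\p\mid na}\Big(1-\frac1{\N\p}\Big)
\prod_{\p\nmid na}\Big(1-\frac{n-1}{\N\p^2}\Big)>0 .
\]
The implied constant depends on $n$, $a$ and the support of $W$, and is
proportional to $\|W\|_{C^1}$.
\end{theorem}

\begin{corollary}\label{sharp}
There is an absolute $\delta>0$ such that, for every nonzero
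$a\in\mathbb{Z}[\zeta_3]$,
\[
\sum_{\substack{\N(c)\leq x\\ (c,3a)=1}}\Kl_3(a;c)
=\frac{2\pi}{\sqrt3}\,\mathfrak{S}_3(a)\,x+O_a(x^{1-\delta}).
\]
Hence the Kloosterman zeta function $\sum_c\Kl_3(a;c)\N(c)^{-s}$ continues
holomorphically to $\mathrm{Re}(s)>1-\delta$, except for a simple pole at $s=1$
which occurs exactly when $a$ is a cube.
\end{corollary}

No automorphic forms are used. Like the classical Sali\'e sum, $\Kl_n(a;c)$ is a
Weyl sum over the roots of a congruence, and we estimate such Weyl sums over any
number field.

\begin{theorem}\label{roots}
Let $F$ be a number field of degree $d$, with ring of integers $\OO$ and
different $\fd$. Let $0\neq h\in\fd^{-1}$ and let $\fn$ be a nonzero ideal of
$\OO$. Let $f\in\OO[Y]$ be monic of degree $n\geq2$. Suppose that $f$ is an
irreducible cubic, or that $f=\prod_{i=1}^n(Y-a_i)$ with distinct $a_i\in\OO$.
Then there is $\delta=\delta(n,d)>0$ such that
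\begin{equation}\label{weyl}
\sum_{(c,\fn)=1}W\Big(\frac cX\Big)
\sum_{\substack{\nu\bmod c\\ f(\nu)\equiv0}}\psi\Big(\frac{h\nu}{c}\Big)
=\mathfrak{S}\,\widehat WX^d+O\big(\|W\|_{C^1}X^{d-\delta}\big),
\end{equation}
where $\mathfrak{S}=0$ in the first case and $\mathfrak{S}$ is given by
\eqref{singular} in the second.
\end{theorem}

The literature on these Weyl sums mostly concerns $F=\mathbb{Q}$. Hooley
\cite{Ho1} saved a small power of $\log X$ for every nonlinear irreducible $f$;
see also \cite{KS}. For products of linear factors, Dartyge and Martin \cite{DM}
obtained an asymptotic formula with a power saving for $n=2$ and with a
logarithmic saving for $n=3,4$, and an upper bound for $n\geq5$. Hooley
\cite{Ho2} reduced the case $f=Y^3+2$ to a conjecture on short Kloosterman sums,
and the underlying parametrization was generalized by Welsh \cite{We}.
Heath-Brown \cite{HB} bounded these short sums when their moduli factor suitably,
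by the $q$-analogue of van der Corput's method (compare \cite{GR}). This controls
a subfamily of the roots, which suffices for the problem of the largest prime
factor of a cubic polynomial (see also \cite{Ir}, \cite{Er}). We use both
Hooley's reduction and Heath-Brown's device. The additional step, which passes
from a subfamily to all roots, is to vary the direction of summation.

The exponent $\delta$ is small and we do not compute it. The method gives
nothing for untwisted hyper-Kloosterman sums, nor for $n\geq5$ and general $a$.

\medskip
Section \ref{sketch} explains the argument in a model case. Section
\ref{prelim} contains the evaluation of $\Kl_n(a;c)$ and some standard
estimates. The theorems are proved in Section \ref{details}, apart from two
lemmas on sums along lines, which are left to Section \ref{technical}.

\bigskip
\noindent{\bf Notation.}
We write $e(x)=e^{2\pi ix}$, $\N$ for the absolute norm of an ideal, and $|x|$
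for the largest absolute value of a conjugate of $x$. The symbol $\Av$ denotes
an average. Fix an integral basis of $\OO$, and let $\mathcal{B}(K)$ be the set
of $k\in\OO$ with all coordinates in $[-K,K]$. For a prime $\p\mid p$ let
$\psi_\p(x)=e(\{\mathrm{Tr}_{F_\p/\mathbb{Q}_p}x\}_p)$, where $\{\cdot\}_p$ is
the $p$-adic fractional part. Then
\begin{equation}\label{product}
\psi(x)=\prod_\p\psi_\p(x)\qquad(x\in F).
\end{equation}
Implied constants may depend on $\varepsilon,F,f,h,\fn$ and the support of $W$.
Constants in exponents depend only on $n$ and $d$. We assume that $X$ is large
and that $\|W\|_{C^1}\leq1$.

\section{Outline of the proof}\label{sketch}

This section is heuristic. Take $F=\mathbb{Q}$, let $f$ be an irreducible cubic
with a root $\theta$, and ignore units and ideal classes. The pairs $(c,\nu)$
correspond to primitive $w\in\mathbb{Z}[\theta]$ of size $L=X^{1/3}$, where $c$
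is the norm of $w$ and $\nu\equiv\theta\bmod w$. So we must bound
\[
\mathcal{S}=\sum_{|w|\asymp L}\Psi(w),\qquad \Psi(w)=e(h\nu/c).
\]

Restrict $\Psi$ to a line $w+ku$ with a small direction $u$, so that $k$ has
nearly $L$ values. By reciprocity,
\[
\Psi(w+ku)\approx e\Big(\frac{A\,\overline{(k-k_0)}}{G}\Big),
\]
where $G=G_u(w)\approx L^3$ is a binary cubic form in $w$ modulo $u$. For
general $G$ this Kloosterman sum is too short to estimate. Suppose, however,
that $G$ has two prime factors of size $L^{3/5}$. Two differencing steps remove
them, and the remaining modulus $L^{9/5}$ is small enough for Weil's bound.

Let $\beta_u(w)$ be a weight of mean one which is supported on these good lines
and constant on each of them. Then $\sum_w\beta_u(w)\Psi(w)$ is small for every
$u$, although the good lines in one direction miss most $w$. The function
$\beta_u-1$ is invariant in the direction $u$, and it averages to nearly zero
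along two further directions. From this we deduce, for $T=X^\eta$ directions in
general position, that
\[
\sum_{|w|\asymp L}\Big|\Av_u\beta_u(w)-1\Big|^2\ll L^{3+\varepsilon}T^{-1/4}.
\]
Hence $\Av_u\beta_u$ can be inserted in $\mathcal{S}$ at no cost. The joint
distribution of the prime factors of $G_u$ and $G_{u'}$ is never computed.

If $f$ splits, then $c=w_1\cdots w_n$ with $\nu\equiv a_i\bmod w_i$. We move
only those $w_i$ which are close to the largest one. The modulus $G$ is now the
product of the other $w_j$ and of the minors $u_iw_j-u_jw_i$. The other $w_j$
are shorter than the line and can be removed by differencing. The minors are
slightly longer than the line, so a good line is one on which each minor has a
prime factor of size a small power of $X$. The main term comes from the range
where only one $w_i$ is large.

\section{Preliminaries}\label{prelim}

\subsection{Multiple Sali\'e sums}

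For prime moduli the following evaluation is in \cite{Du}.

\begin{lemma}\label{evaluation}
For $n$ odd, $F=\mathbb{Q}(\zeta_n)$ and $(c,na)=1$, we have
\[
\Kl_n(a;c)=\sum_{\substack{\nu\bmod c\\ \nu^n\equiv a}}\psi\Big(\frac{n\nu}{c}\Big).
\]
\end{lemma}

\begin{proof}
By \eqref{product} both sides factor over $\p^e\,\|\,c$, and
$\lambda(x)=\psi_\p(x/c)$ is a primitive additive character modulo $\p^e$. Let
$\varrho=(\cdot/\p)_n$.

Let $e=1$, and let $\tau$ denote Gauss sums formed with $\lambda$. Taking
multiplicative Fourier transforms in $a$, we need
\[
\prod_{j=1}^{n}\tau(\chi\varrho^j)=\N\p^{(n-1)/2}\chi(n)^{-n}\tau(\chi^n)
\]
for every character $\chi$ modulo $\p$. This is the Hasse--Davenport product
formula, because $\tau(\varrho^j)\tau(\varrho^{-j})=\N\p$ for $0<j<n$.

Let $e\geq2$ and $l=\lfloor e/2\rfloor$. Multiply $x_j$ by $1+s_j$, and average
over $s_j\in\p^{e-l}$ with $\sum s_j=0$. Only the terms with
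$x_1\equiv\dots\equiv x_n\bmod\p^l$ survive. For these, $x_j=\nu(1+s_j)$ with
$s_j\in\p^l$ and a unique root $\nu$ of $\nu^n\equiv a\bmod\p^e$. The residue
symbols multiply to $\varrho(\nu)^{en(n+1)/2}=1$. Put $Q(s)=-\sum_{i<j}s_is_j$.
Since $3l\geq e$, the condition $\prod(1+s_j)\equiv1$ gives
$\sum x_j\equiv n\nu+\nu Q(s)$, and inside $Q$ we may replace $s_n$ by
$-s_1-\dots-s_{n-1}$. The substitution $s_j=\sum_{i=1}^{n-1}y_i\zeta_n^{ij}$ is
invertible at $\p$ and turns $Q$ into $n\sum_{i<n/2}y_iy_{n-i}$. Each pair
$(y_i,y_{n-i})$ contributes $\N\p^e$.
\end{proof}

\subsection{Lattice points}

\begin{lemma}\label{lattice}
{\rm(1)} Let $\mathcal{L}$ be a fixed subgroup of rank $s$ in the ring of
integers of a number field of degree $d'$, and let $\fe$ be a nonzero ideal of
that ring. The number of nonzero $\xi\in\mathcal{L}\cap\fe$ with $|\xi|\leq H$
is $O(H^s\N\fe^{-s/d'})$.

{\rm(2)} Let $\Lambda\subset\OO^2$ be an $\OO$-submodule of index $I^d$ whose
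nonzero vectors have length at least $\lambda$. If $K\geq I/\lambda$, then every
coset of $\Lambda$ contains a proportion $I^{-d}(1+O(I/(\lambda K)))$ of
$\mathcal{B}(K)^2$.
\end{lemma}

\begin{proof}
Nonzero elements of $\fe$ satisfy $|\xi|\geq\N\fe^{1/d'}$, which gives (1). For
(2), let $\lambda_1\leq\dots\leq\lambda_{2d}$ be the successive minima of
$\Lambda$. Among $d+1$ vectors independent over $\mathbb{Q}$, two are
independent over $F$. Multiplying these by the integral basis shows that
$\lambda_{2d}\ll\lambda_{d+1}$. Minkowski's second theorem gives
$\lambda^d\lambda_{d+1}^d\ll I^d$. So $\Lambda$ has a fundamental domain of
diameter $O(I/\lambda)$.
\end{proof}

\subsection{Complete exponential sums}

We use Weil's bound \cite{Wei} in the following form.

\begin{lemma}\label{weil}
Let $\lambda$ be a nontrivial additive character of $\mathbb{F}_q$. Let
$\phi\in\mathbb{F}_q(x)$ have degree at most $D$ and at least one simple pole.
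Then the sum of $\lambda(\phi(x))$ over the $x\in\mathbb{F}_q$ which are not
poles is $O_D(q^{1/2})$.
\end{lemma}

We say that $\Phi:\OO/\p\to\mathbb{C}$ is \emph{of Kloosterman type} if
$|\Phi|\leq1$ and
\[
\Phi(k)=\lambda\big((k-k_0)^{-1}\big)
\]
outside at most $n$ residue classes, for some $k_0\in\OO/\p$ and some nontrivial
additive character $\lambda$ of $\OO/\p$.

\section{Proof of the main theorems}\label{details}

\subsection{Reduction}\label{reduction}

We begin with Theorem \ref{roots}. Let $E=F[Y]/(f)$, let $\theta\in E$ be the
class of $Y$, and let $\Nm$ be the norm from $E$ to $F$. In the cubic case put
$R=\OO[\theta]$. In the split case $E=F^n$ and $\theta=(a_1,\dots,a_n)$, and we
put $R=\OO^n$. Choose representatives $\fa\subset R$ for the ideal classes of
the maximal order $\OO_E$. Fix a positive integer $\Delta$ divisible by
$(n^2)!$ and by the norms of $\fd$, $h\fd$, $\fn$, $\mathrm{disc}(f)$ and all
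the $\fa$. Let $S$ be the set of primes of $\OO$ dividing $\Delta$. For
$\p\notin S$, the ring $R_\p=R\otimes_\OO\OO_\p$ is maximal and equals
$\OO_\p[\theta]$, and $\psi_\p$ has conductor $\OO_\p$.

Let $\eta>0$ be sufficiently small in terms of $n$ and $d$. Write
$(c)=\fc_0\fc_1$, where $\fc_0$ is composed of primes in $S$ and $\fc_1$ is
prime to $\Delta$. The condition $(c,\fn)=1$ concerns only $\fc_0$, and there
are $O(X^\varepsilon)$ possible $\fc_0$. By Hensel's lemma $f$ has $O(1)$ roots
modulo $\fc_0$ and $O(X^\varepsilon)$ roots modulo $c$. So, by Lemma
\ref{lattice}(1), we may assume that
\begin{equation}\label{c0}
\N\fc_0\leq X^{\eta/2},
\end{equation}
at the cost of $O(X^{d-\eta/2+\varepsilon})$.

A root $\nu$ modulo $c$ is determined by a root $\nu_0$ modulo $\fc_0$ and the
ideal $\m=(\fc_1,\theta-\nu)$ of $\OO_E$. The ideals $\m$ which occur are those
prime to $\Delta$ for which $\OO_E/\m$ is a cyclic $\OO$-module and
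$\Nm\m=\fc_1$.

In the split case $\m=(\m_1,\dots,\m_n)$, where the $\m_i$ are pairwise coprime
ideals of $\OO$ with product $\fc_1$, and $\nu\equiv a_i\bmod\m_i$. Here we
first separate the main term. Fix a smooth $\phi:\mathbb{R}\to[0,1]$ which is
$1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$, and put
\[
U=X^{1/(4n)},\qquad \Omega_i=\prod_{j\neq i}\phi\Big(\frac{\N\m_j}{U}\Big).
\]
Let $\mathcal{M}_i$ be the left side of \eqref{weyl}, restricted to \eqref{c0}
and weighted by $\Omega_i$. It is evaluated in Section \ref{mainterm}. Some
$\N\m_i$ always exceeds $2U$. Hence the remaining weight $1-\sum_i\Omega_i$
vanishes unless at least two of the $\N\m_j$ exceed $U$.

We now parametrize the rest of the sum in the split case, and the whole sum in
the cubic case. For a unique representative $\fa$ we have $\fa\m=w\OO_E$ with
$w\in R$. Then $c=\kappa\Nm w$, where $\kappa$ generates $\fc_0(\Nm\fa)^{-1}$.
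The pair $(\kappa,w)$ is unique up to the action of $\OO_E^\times$. By
Dirichlet's unit theorem there is a smooth function $\omega$ on
$E_\infty^\times$ with $\sum_{\epsilon\in\OO_E^\times}\omega(\epsilon w)=1$,
which is invariant under positive real scalings of each simple factor of $E$ and
compactly supported modulo these scalings. We insert $\omega(w)$ and sum over
all pairs $(\kappa,w)$. On the support of the weights all conjugates of $\kappa$
are of size $\asymp\N\fc_0^{1/d}$. This leaves $O(1)$ values of $\kappa$ for each
$\fc_0$ and $\fa$. Fix $\fc_0,\nu_0,\fa,\kappa$ and put $g=h/\kappa$.

Let $\Nm w\neq0$ and $\p\notin S$. Call $w$ \emph{primitive at $\p$} if
$R_\p/wR_\p$ is a cyclic $\OO_\p$-module. This ring is then
$\OO_\p/(\Nm w)$, so $\theta\equiv\nu_\p\bmod wR_\p$ for some
$\nu_\p\in\OO_\p$, which is unique modulo $\Nm w$. Define
\[
\Psi(w)=\prod_{\p\notin S}\psi_\p\Big(\frac{g\nu_\p}{\Nm w}\Big)
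\]
if $w$ is primitive at every $\p\notin S$, and $\Psi(w)=0$ otherwise. Put
$\chi(w)=\prod_{\p\in S}\psi_\p(g\nu_0/\Nm w)$ if the part of $w\OO_E$ above $S$
is $\fa$, and $\chi(w)=0$ otherwise. By \eqref{product}, the summand
$\psi(h\nu/c)$ is $\chi(w)\Psi(w)$.

Let $b=\Delta^s\N\fc_0$ with $s$ fixed and large. Then $b\leq X^\eta$, the
function $\chi$ is periodic modulo $bR$, and
\begin{equation}\label{hyp}
bg\in\OO,\qquad |g|\ll1,\qquad
v_\p(\Nm w)\leq v_\p(b)\ \text{ for $\p\in S$ and $\chi(w)\neq0$}.
\end{equation}
Both $b$ and $g$ are units outside $S$. In the split case we also apply a smooth
dyadic partition of unity to each $\N\m_j$. We arrive at $O(X^\varepsilon)$ sums
\[
\mathcal{S}=\sum_{w\in R}V(w/L)\chi(w)\Psi(w),
\]
where $V$ is supported in a fixed compact subset of $E_\infty^\times$ and
$\|V\|_{C^1}\ll1$. In the cubic case $X^{1/4}\leq L\ll X^{1/3}$. In the split
case $w/L=(w_1/L_1,\dots,w_n/L_n)$, and after relabelling
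\begin{equation}\label{sizes}
L_1\geq\dots\geq L_n\gg1,\qquad L_2\gg X^{1/(4nd)},\qquad L_1\cdots L_n\ll X.
\end{equation}
It is enough to prove that, for some $\delta_0=\delta_0(n,d)>0$,
\begin{equation}\label{goal}
\mathcal{S}\ll X^{d-\delta_0}.
\end{equation}

\subsection{Sums along lines}

The next two lemmas are proved in Section \ref{technical}. The first is a form
of the reciprocity used in \cite{Ho2} and \cite{HB}. A polynomial identity of
the shape \eqref{identity} also appears in \cite{Ex}.

\begin{lemma}\label{reciprocity}
Let $w,u\in R$ with $\chi(w)\neq0$. Put $w(k)=w+kbu$ and $N(k)=\Nm w(k)$.
Suppose that $0\neq G\in\OO$ and $P\in\OO[k]$ satisfy
\begin{equation}\label{identity}
G\theta-P(k)\in w(k)R[k].
\end{equation}
Then for $k\in\OO$,
\[
\Psi(w(k))=\psi\Big(\frac{gP(k)}{GN(k)}\Big)\Phi_S(k)
\prod_{\p\mid G,\ \p\notin S}\Phi_\p(k).
\]
Here $|\Phi_S|=1$, and $\Phi_S$ is periodic modulo the part of $(b^3G)$ composed
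of primes in $S$. The function $\Phi_\p$ is periodic modulo $\p^{v_\p(G)}$. It
is given by
\begin{equation}\label{local}
\Phi_\p(k)=\psi_\p\Big(\frac{g\nu_\p}{N(k)}-\frac{gP(k)}{GN(k)}\Big)
\end{equation}
if $w(k)$ is primitive at $\p$, and it is zero otherwise. In particular,
\begin{equation}\label{localunit}
\Phi_\p(k)=\psi_\p\Big(-\frac{gP(k)}{GN(k)}\Big)\qquad\text{if }\p\nmid N(k).
\end{equation}
\end{lemma}

The second is a number field version of Heath-Brown's estimate in \cite{HB}.

\begin{lemma}\label{corput}
Let $1\leq r\leq n^2$ and $2\leq T\leq K\leq X$. Let $\q_0,\dots,\q_r$ be
pairwise coprime ideals of $\OO$, with $\q_0$ squarefree and prime to $\Delta$.
Assume that
\[
T^{rd+2}\leq\N\q_0\leq K^{2d}T^{-rd-2},\qquad
\N\q_i\leq(K/T^2)^d\quad(1\leq i\leq r).
\]
Let $\Theta_i$ be periodic modulo $\q_i$ with $|\Theta_i|\leq1$, and let
$\Phi_\p$ be of Kloosterman type for each $\p\mid\q_0$. Then
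\[
\Av_{k\in\mathcal{B}(K)}\Theta_1(k)\cdots\Theta_r(k)\prod_{\p\mid\q_0}\Phi_\p(k)
\ll X^\varepsilon T^{-1/2^{r}}.
\]
\end{lemma}

\subsection{The case of an irreducible cubic}

Write $f=Y^3+f_2Y^2+f_1Y+f_0$, and put
\[
T=\lfloor X^\eta\rfloor,\qquad K=L/T^4,\qquad Z=T^{6d+3},\qquad H=L^{3d/5}.
\]
For integers $1\leq t\leq T$ we use the direction
\[
u_t=\frac{f(t)}{t-\theta}=\theta^2+(t+f_2)\theta+t^2+f_2t+f_1 .
\]
By Vandermonde's determinant, any three of the $u_t$ form a basis of $E$ over
$F$. For $w\in R$ write
\[
(t-\theta)w=x+y\theta+z\theta^2,\qquad \xi_t(w)=y-(f_2+\theta)z .
\]
The map $\xi_t:R\to\OO+\OO\theta$ is $\OO$-linear with kernel $\OO u_t$.

\subsubsection{Inserting the weights}

Let $\mathcal{P}_1$ and $\mathcal{P}_2$ be the sets of prime ideals of $\OO_E$
whose norm is a rational prime in $(H,2H]$ and $(2H,4H]$ respectively. By the
prime ideal theorem,
\[
\mu=\sum_{\fP_1\in\mathcal{P}_1,\,\fP_2\in\mathcal{P}_2}\frac1{\N(\fP_1\fP_2)}
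\gg(\log X)^{-2}.
\]
Put $\beta_t(w)=0$ if $\xi_t(w)=0$, and otherwise
\[
\beta_t(w)=\mu^{-1}\#\{(\fP_1,\fP_2)\in\mathcal{P}_1\times\mathcal{P}_2:
\fP_1\fP_2\mid\xi_t(w)\}.
\]
Then $\beta_t(w)\ll X^\varepsilon$ for $|w|\ll L$. Define
\[
A_t\gamma(w)=\Av_{k\in\mathcal{B}(K)}\gamma(w+kbu_t).
\]
The $A_t$ are commuting self-adjoint contractions on $\ell^2(R)$, and
$A_t\beta_t=\beta_t$.

We claim that for distinct $t,t',t''$ and all $w$,
\begin{equation}\label{firstmoment}
A_{t'}A_{t''}\beta_t(w)=1+O(1/T).
\end{equation}
The elements $\alpha=b\xi_t(u_{t'})$ and $\alpha'=b\xi_t(u_{t''})$ are
independent over $F$ and of size $O(T^4)$. In particular they are prime to every
$\fP_1\fP_2$. Since $\mathbb{Z}$ maps onto $\OO_E/\fP_1\fP_2$, the condition
\[
\xi_t(w)+k\alpha+k'\alpha'\in\fP_1\fP_2
\]
defines a coset of an $\OO$-module $\Lambda\subset\OO^2$ of index
$I^d=\N(\fP_1\fP_2)$. Here $I\asymp L^{6/5}$. For nonzero $(k,k')\in\Lambda$ we
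have $|k\alpha+k'\alpha'|\geq I^{1/3}$. So Lemma \ref{lattice}(2) applies with
$\lambda\asymp I^{1/3}T^{-4}$, and its relative error is $O(T^8L^{-1/5})$. At
most one pair $(k,k')$ makes $\xi_t(w)+k\alpha+k'\alpha'$ vanish, and omitting
it changes the average by $O(X^\varepsilon H^2K^{-2d})$. This proves
\eqref{firstmoment}.

Put $\gamma_t(w)=V(w/L)(\beta_t(w)-1)$. For $k\in\mathcal{B}(K)$ we have
$|kbu_t|\ll L/T$, so a shift by $kbu_t$ changes $V(w/L)$ by $O(1/T)$. Hence,
pointwise,
\[
A_t\gamma_t=\gamma_t+O(X^\varepsilon/T),\qquad
A_{t'}A_{t''}\gamma_t\ll X^\varepsilon/T\quad(t,t',t''\text{ distinct}).
\]
All these functions are supported on $|w|\ll L$. Normalize the inner product on
$\ell^2(R)$ by the factor $L^{-3d}$, and let $M=\Av_{t'}A_{t'}^2$. For each $t$,
\[
\|M\gamma_t\|^2=\Av_{t',t''}\|A_{t'}A_{t''}\gamma_t\|^2\ll X^\varepsilon T^{-1},
\]
and therefore
\[
\Av_{t'}\|A_{t'}\gamma_t\|^2=\langle M\gamma_t,\gamma_t\rangle
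\ll X^\varepsilon T^{-1/2}.
\]
It follows that
\[
\Big\|\Av_t\gamma_t\Big\|^2
=\Av_{t,t'}\langle A_{t'}\gamma_t,\gamma_{t'}\rangle+O(X^\varepsilon/T)
\ll X^\varepsilon T^{-1/4}.
\]
We may thus insert $\Av_t\beta_t(w)$ in $\mathcal{S}$, by the Cauchy--Schwarz
inequality. Then we shift $w$ by $kbu_t$, which preserves $\beta_t$ and $\chi$.
This gives
\begin{equation}\label{cubiclines}
\mathcal{S}=\Av_t\sum_wV(w/L)\beta_t(w)\chi(w)
\Av_{k\in\mathcal{B}(K)}\Psi(w+kbu_t)+O(X^{d+\varepsilon}T^{-1/8}).
\end{equation}

\subsubsection{Removing degenerate lines}

Fix $t$ and write $\xi=\xi_t(w)$, so that $|\xi|\ll TL$. Call $w$ \emph{regular}
if
\begin{enumerate}
\item[(i)] every conjugate of $\xi$ has absolute value at least $L/Z$;
\item[(ii)] no ideal $\fE$ of $\OO_E$ with $\N\fE>Z$ satisfies $\fE^2\mid\xi$;
\item[(iii)] no ideal $\fe$ of $\OO$ with $\N\fe>Z$ divides both $y$ and $z$.
\end{enumerate}
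The $\xi$ violating (i) lie in finitely many slabs of width $O(L/Z)$. We count
the others by Lemma \ref{lattice}(1). The number of excluded $\xi$ is
\[
\ll(TL)^{2d}\Big(\frac1Z+\sum_{\N\fE>Z}\N\fE^{-4/3}+\sum_{\N\fe>Z}\N\fe^{-2}\Big)
\ll\frac{L^{2d}}T .
\]
Each $\xi$ comes from $O(L^d)$ elements $w$. So the irregular $w$ contribute
$O(X^{d+\varepsilon}/T)$ to \eqref{cubiclines}.

\subsubsection{Regular lines}

Let $w$ be regular with $V(w/L)\beta_t(w)\chi(w)\neq0$. Put
$\varphi=y\theta+z\theta^2$ and $x_k=x+kbf(t)$, so that
$(t-\theta)w(k)=x_k+\varphi$. Denote conjugates over $F$ by the indices $1,2,3$.
For $\{i,j,l\}=\{1,2,3\}$ we have
\begin{equation}\label{differences}
\varphi_i-\varphi_j=(\theta_i-\theta_j)\big(y-(f_2+\theta_l)z\big).
\end{equation}
Hence the determinant of $1,\varphi,\varphi^2$ in the basis $1,\theta,\theta^2$
is $G=\Nm\xi\neq0$. By Cramer's rule $G\theta=P_0(\varphi)$, where
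$P_0\in\OO[Y]$ has degree at most two. So \eqref{identity} holds with
$P(k)=P_0(-x_k)$. By partial fractions,
\[
\frac{P(k)}{GN(k)}=f(t)\sum_{i=1}^3
\frac{\theta_i}{(x_k+\varphi_i)\prod_{j\neq i}(\varphi_j-\varphi_i)} .
\]
For $k\in\mathcal{B}(K)$ all conjugates of $x_k+\varphi$ are $\gg L$ in absolute
value. By (i) and \eqref{differences}, the factor $\psi(gP/GN)$ in Lemma
\ref{reciprocity} is $1+O(T^3Z^2L^{-3})$.

Next we factor $G$. Let $\fs$ be the part of $(G)$ composed of the primes which
lie in $S$, divide $f(t)$, or divide $G$ twice. Suppose that $\p\notin S$ and
$\p^2\mid G$. Then either $\fP^2\mid\xi$ for some $\fP\mid\p$, or the polynomial
$y-(f_2+Y)z$ vanishes at two distinct roots of $f$ modulo $\p$, in which case
$\p$ divides $y$ and $z$. By (ii) and (iii), the radical of $\fs$ has norm
$O(T^{3d}Z^2)$. Writing $(\xi)$ as a square times a squarefree ideal and using
(ii) again, we get $\N\fs\ll Z^2(T^{3d}Z^2)^3$.

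Since $\beta_t(w)\neq0$, two distinct primes $\p_1,\p_2$ of $\OO$ of norm
$\asymp H$ divide $G$. They are too large to divide $\fs$. Thus
\[
(G)=\fs\,\p_1\p_2\,\q_0
\]
with pairwise coprime factors and $\q_0$ squarefree. We have
$(L/Z)^{3d}\leq\N(G)\ll(TL)^{3d}$, so $L^d\leq\N\q_0\leq L^{19d/10}$ for small
$\eta$.

Let $\p\mid\q_0$, and work in an unramified extension of $F_\p$ which splits
$f$. As $v_\p(G)=1$, \eqref{differences} shows that exactly two of the
$\varphi_i$ are congruent, say $\varphi_1\equiv\varphi_2\not\equiv\varphi_3$.
Being the only double root of a polynomial over $\OO/\p$, the class of
$\varphi_1$ lies in $\OO/\p$. Now $P_0(\varphi_i)=G\theta_i\equiv0$ for every
$i$. Also $P_0\not\equiv0\bmod\p$, since otherwise $P_0/G$ would be integral and
$\theta_1\equiv\theta_2$. So $P_0\equiv c_\p(Y-\varphi_1)(Y-\varphi_3)$ with a
unit $c_\p\in\OO_\p$. Outside the two classes $k$ for which $\p\mid N(k)$,
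\[
\frac{P(k)}{N(k)}\equiv\frac{c_\p f(t)}{x+\varphi_1+kbf(t)}\bmod\p .
\]
The map $v\mapsto\psi_\p(-gv/G)$ is a nontrivial character of $\OO/\p$. By
\eqref{localunit}, $\Phi_\p$ is of Kloosterman type.

We apply Lemma \ref{corput} with $r=3$ and $(\q_1,\q_2,\q_3)=(b^3\fs,\p_1,\p_2)$.
The average over $k$ in \eqref{cubiclines} is $O(X^\varepsilon T^{-1/8})$. Hence
$\mathcal{S}\ll X^{d+\varepsilon}T^{-1/8}$, which proves \eqref{goal}.

\subsection{The case of a split polynomial}

Let $A$ be an integer which is large in terms of $n$ and $d$, and let $\eta$ be
small in terms of $A$. Put $T_j=\lfloor X^\eta\rfloor^{A^j}$. One of the $n$
intervals $(L_1/T_{j+1},L_1/T_j]$, $0\leq j<n$, contains none of
$L_2,\dots,L_n$. For this $j$ put $T=T_j$. Then $b\leq T$, and there is
$1\leq m\leq n$ such that
\begin{equation}\label{gap}
L_i>L_1/T\quad(i\leq m),\qquad L_i\leq L_1/T^A\quad(i>m).
\end{equation}
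Put $K=L_1/T^{n+2}$ and $Z=T^{nd+1}$. For $1\leq t\leq T$ we use the direction
\[
u=(u_1,\dots,u_n)=(1,t,\dots,t^{m-1},0,\dots,0).
\]
A shift by $kbu$ with $k\in\mathcal{B}(K)$ changes $V(w/L)$ by $O(1/T)$. It
preserves the $w_j$ with $j>m$ and the minors
\[
D_{ij}=u_iw_j-u_jw_i\qquad(i,j\leq m).
\]
Below, $\Av_w$ is the average over a box $|w_i|\ll L_i$ which contains the
support of $V(w/L)$ and its shifts. On this box $|D_{ij}|\ll T^{n-1}L_1$.

\subsubsection{Inserting the weights}

To the pairs $i<j\leq m$ assign distinct intervals
$(2^sT^{Ad},2^{s+1}T^{Ad}]$ with $0\leq s<n^2$. Let $\mathcal{P}_{ij}$ be the set
of primes of $\OO$ with norm in the assigned interval. Put
\[
\mu_{ij}=\sum_{\p\in\mathcal{P}_{ij}}\frac1{\N\p}\gg\frac1{\log X},\qquad
\beta_t(w)=\prod_{i<j\leq m}\frac{\#\{\p\in\mathcal{P}_{ij}:\p\mid D_{ij}\}}{\mu_{ij}} .
\]
For $m=1$ this means $\beta_t=1$.

We compute the mean values of $\beta_t$ and $\beta_t\beta_{t'}$ by expanding the
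products. There are $T^{O(A)}$ terms, each defined by congruences on
$w_1,\dots,w_m$ to a modulus $T^{O(A)}$. Replacing each term by its density
costs $T^{O(A)}/L_m\ll1/T$ in total. Conditions at distinct primes are
independent. If $t\neq t'$, the two forms $D_{ij}$ attached to $t$ and $t'$ are
independent modulo every $\p\in\mathcal{P}_{ij}$, because their determinant is a
nonzero integer of absolute value at most $T^{2n}$. Therefore
\[
\Av_w\beta_t=1+O(1/T),\qquad
\Av_w\beta_t\beta_{t'}=1+O(1/T)\quad(t\neq t'),\qquad
\Av_w\beta_t^2\ll X^\varepsilon .
\]
As in Tur\'an's variance argument, $\Av_w|\Av_t\beta_t-1|^2\ll X^\varepsilon/T$.
Inserting the weights and shifting, we get
\begin{equation}\label{splitlines}
\mathcal{S}=\Av_t\sum_wV(w/L)\beta_t(w)\chi(w)
\Av_{k\in\mathcal{B}(K)}\Psi(w+kbu)+O(X^{d+\varepsilon}T^{-1/2}).
\end{equation}

\subsubsection{Removing degenerate lines}

Fix $t$, let $V(w/L)\neq0$, and put
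\[
G=\prod_{i<j\leq m}D_{ij}\prod_{j>m}w_j .
\]
We refer to these $D_{ij}$ and $w_j$ as the \emph{factors} of $G$. Call $w$
\emph{regular} if
\begin{enumerate}
\item[(i)] every conjugate of every $D_{ij}$, $i<j$, has absolute value at least $1$;
\item[(ii)] no factor is divisible by the square of an ideal of norm $>Z$;
\item[(iii)] no two factors have a common divisor of norm $>Z$.
\end{enumerate}
Condition (i) fails on a proportion $O(1/L_m)$ of the box. Now take a factor and
fix all variables except one which occurs in it. The factor is an injective
function of that variable. By Lemma \ref{lattice}(1) and \eqref{gap}, it is a
nonzero multiple of a given ideal $\fe$ for a proportion $O(T^{nd}/\N\fe)$ of
the values of the variable. Summing over squares $\fe$ shows that (ii) fails on
a further proportion $O(1/T)$. For (iii), choose a variable which occurs in the
first factor but not in the second, and sum over the $O(X^\varepsilon)$ divisors
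of the second. In all, the irregular $w$ form a proportion $O(X^\varepsilon/T)$
of the box. By the Cauchy--Schwarz inequality they contribute
$O(X^{d+\varepsilon}T^{-1/2})$ to \eqref{splitlines}.

\subsubsection{Regular lines}

Let $w$ be regular with $V(w/L)\beta_t(w)\chi(w)\neq0$. Put
\[
P(k)=G\sum_{i\leq m}a_i\prod_{j\leq m,\ j\neq i}\frac{u_iw_j(k)}{D_{ij}}\in\OO[k].
\]
Since $u_iw_j(k)=D_{ij}+u_jw_i(k)$, we have $P(k)\equiv Ga_i$ modulo
$w_i(k)\OO[k]$ for $i\leq m$. For $j>m$, both $P$ and $G$ are divisible by
$w_j$. So \eqref{identity} holds, and
\begin{equation}\label{splitphase}
\frac{P(k)}{GN(k)}=\frac1{\prod_{j>m}w_j}\sum_{i\leq m}
\frac{a_iu_i^{m-1}}{w_i(k)\prod_{j\leq m,\,j\neq i}D_{ij}} .
\end{equation}
By (i), the factor $\psi(gP/GN)$ in Lemma \ref{reciprocity} is
$1+O(T^{n^2}/L_m)$ for $k\in\mathcal{B}(K)$.

Let $\fs$ be the part of $(G)$ composed of the primes which lie in $S$, divide
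$t$, or divide $G$ twice. By (ii) and (iii), its radical has norm
$O(T^dZ^{n^4})$. By (ii) again, $\N\fs\ll T^C$, where $C=C(n,d)$ does not depend
on $A$. Choose $\p_{ij}\in\mathcal{P}_{ij}$ dividing $D_{ij}$. For $A>C$ these
primes do not divide $\fs$. Thus
\begin{equation}\label{factorization}
(G)=\fs\prod_{i<j\leq m}\p_{ij}\fe_{ij}\prod_{j>m}\fe_j,\qquad
\p_{ij}\fe_{ij}\mid D_{ij},\quad\fe_j\mid w_j,
\end{equation}
where the ideals on the right are pairwise coprime and all except $\fs$ are
squarefree. By \eqref{gap}, each $\fe_{ij}$ and each $\fe_j$ has norm
$O((T^{n-A}L_1)^d)$, which is at most $(K/T^2)^d$ for large $A$. For small
$\eta$, the norms of $b^3\fs$ and of the $\p_{ij}$ are also at most $(K/T^2)^d$.
It remains to choose $\q_0$ among these ideals.

Suppose that $m=1$, and take $\q_0=\fe_2$. Then $\N\q_0\gg L_2^dT^{-C}$, which
exceeds $T^{n^2d+2}$ by \eqref{sizes}. Let $\p\mid\q_0$. If $\p\nmid w_1(k)$,
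then $w(k)$ is primitive at $\p$ with $\nu_\p=a_2$. Since $P=Ga_1$,
\eqref{local} gives
\[
\Phi_\p(k)=\psi_\p\Big(\frac{g(a_2-a_1)}{(w_1+kb)w_2\cdots w_n}\Big),
\]
which is of Kloosterman type.

Suppose that $m\geq2$, and take $\q_0=\p=\p_{12}$. Its norm exceeds $T^{n^2d+2}$
for large $A$. Modulo $\p$ we have $u_1w_2(k)\equiv u_2w_1(k)$, and
$u_1D_{2j}\equiv u_2D_{1j}$ for $3\leq j\leq m$. The factors of $G$ other than
$D_{12}$ are units at $\p$. So, outside the at most $m$ classes $k$ for which
$\p\mid N(k)$, \eqref{splitphase} gives
\[
D_{12}\frac{P(k)}{GN(k)}\equiv
\frac{a_1-a_2}{(w_1+kb)\prod_{3\leq j\leq m}D_{1j}\prod_{j>m}w_j}\bmod\p .
\]
Here we used $u_1=1$. As $v_\p(D_{12})=1$, \eqref{localunit} shows that
$\Phi_\p$ is of Kloosterman type.

In both cases Lemma \ref{corput} applies. We take for $\q_1,\dots,\q_r$ the
other ideals in \eqref{factorization}, with $b^3\fs$ in place of $\fs$, so that
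$r\leq n^2$. Together with \eqref{splitlines} this gives
$\mathcal{S}\ll X^{d+\varepsilon}T^{-1/2^{n^2}}$, which proves \eqref{goal}.

\subsection{The main term}\label{mainterm}

Let $f$ be split. Put $\sigma_{i,\p}=1-1/\N\p$ for $\p\mid\fn$, and otherwise
\[
\sigma_{i,\p}=\int_{\OO_\p}\
\sum_{\substack{\nu\in\OO_\p/c\OO_\p\\ f(\nu)\equiv0}}
\psi_\p\Big(\frac{h(\nu-a_i)}c\Big)\,\mathrm{d}c,
\]
where $\OO_\p$ has measure one. Let $\p\nmid\fn\,h\fd\,\mathrm{disc}(f)$,
$j\neq i$ and $e\geq1$. Evaluating a Ramanujan sum gives
\begin{equation}\label{ramanujan}
\int_{v_\p(c)=e}\psi_\p\Big(\frac{h(a_j-a_i)}{c}\Big)\mathrm{d}c=
\begin{cases}-\N\p^{-2},&e=1,\\ 0,&e\geq2.\end{cases}
\end{equation}
So $\sigma_{i,\p}=1-(n-1)\N\p^{-2}$ for these primes, and we may define
\begin{equation}\label{singular}
\mathfrak{S}=\sum_{i=1}^n\prod_\p\sigma_{i,\p}.
\end{equation}

To evaluate $\mathcal{M}_i$, fix $\fc_0$, $\nu_0$ and the $\m_j$ with $j\neq i$.
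There are $O(U^n)$ choices, and $\fb=\fc_0\prod_{j\neq i}\m_j$ has norm
$O(U^n)$. The modulus $c$ runs over all elements with $v_\p(c)=v_\p(\fb)$ for
$\p\mid\Delta\fb$, and it determines $\nu$. By \eqref{product},
\[
\psi\Big(\frac{h\nu}c\Big)=\psi\Big(\frac{ha_i}c\Big)
\prod_{\p\in S}\psi_\p\Big(\frac{h(\nu_0-a_i)}c\Big)
\prod_{j\neq i}\prod_{\p\mid\m_j}\psi_\p\Big(\frac{h(a_j-a_i)}c\Big).
\]
The first factor is $1+O(1/X)$. The other factors and the conditions on $c$ are
periodic modulo $\Delta\N\fb^2$. Hence the sum over $c$ equals $\widehat WX^d$
times a product of local integrals, with an error $O(U^{2n}X^{d-1})$.

By \eqref{ramanujan}, the product of local integrals is
$O(\N\fc_0^{-1}\prod_{j\neq i}\N\m_j^{-2})$. So we may remove the weight
$\Omega_i$ and the restriction \eqref{c0} at the cost of
$O(X^d(U^{-1}+X^{-\eta/4}))$. The completed sum over $\fc_0$, $\nu_0$ and the
pairwise coprime $\m_j$ factors over the primes, and we obtain
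\begin{equation}\label{Mi}
\mathcal{M}_i=\widehat WX^d\prod_\p\sigma_{i,\p}
+O\big(X^{d-1/4}+X^{d-\eta/4}\big).
\end{equation}

\subsection{Conclusion}

Theorem \ref{roots} follows from Section \ref{reduction}, \eqref{goal} and
\eqref{Mi}.

For Theorem \ref{main}, use Lemma \ref{evaluation} and take $f=Y^n-a$, $h=n$
and $\fn=(na)$. If $a$ is an $n$-th power, then $f$ splits into distinct linear
factors over $\OO$, and \eqref{singular} equals $\mathfrak{S}_n(a)$. This is
positive because $\N\p\equiv1\bmod n$ for $\p\nmid n$. If $n=3$ and $a$ is not a
cube, then $f$ is irreducible.

For Corollary \ref{sharp}, approximate the indicator function of $1<|x|\leq2$ by
a smooth $W$ with $\|W\|_{C^1}\ll X^{\delta/2}$, which differs from it only
within $X^{-\delta/2}$ of the boundary. Since
$\Kl_3(a;c)\ll\N(c)^\varepsilon$, the total error is
$O(X^{2-\delta/2+\varepsilon})$. Now sum over dyadic $X$, and note that
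$\mathbb{Z}[\zeta_3]$ has covolume $\sqrt3/2$ in $\mathbb{C}$. The statement
about the zeta function follows by partial summation.

\section{Estimation of sums along lines}\label{technical}

\begin{proof}[Proof of Lemma \ref{reciprocity}]
Since $\chi(w(k))=\chi(w)\neq0$, \eqref{hyp} gives $N(k)\neq0$ and
$v_\p(N(k))\leq v_\p(b)$ for all $k\in\OO$ and $\p\in S$. Put
\[
\Phi_S(k)=\prod_{\p\in S}\psi_\p\Big(-\frac{gP(k)}{GN(k)}\Big),
\]
and define $\Phi_\p$ as in the statement for every $\p\notin S$. By
\eqref{product},
\[
\Psi(w(k))=\psi\Big(\frac{gP(k)}{GN(k)}\Big)\Phi_S(k)\prod_{\p\notin S}\Phi_\p(k).
\]
Let $\p\notin S$ and $\p\nmid G$. Then \eqref{identity} gives
$\theta\equiv P(k)/G$ modulo $w(k)R_\p$. As $R_\p=\OO_\p[\theta]$, the element
$w(k)$ is primitive at $\p$ and $\Phi_\p(k)=1$. This proves the factorization.
If $\p\nmid N(k)$, then $w(k)$ is primitive at $\p$ and $g\nu_\p/N(k)$ is
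integral, which gives \eqref{localunit}.

It remains to find the periods. Let $\p\in S$ and $k'\equiv k\bmod b^3G\OO_\p$.
Both $P$ and $N$ have coefficients in $\OO$, so
\[
\frac gG\Big(\frac{P(k)}{N(k)}-\frac{P(k')}{N(k')}\Big)
\in\frac{gb^3}{N(k)N(k')}\OO_\p\subset\OO_\p
\]
by \eqref{hyp}. This gives the period of $\Phi_S$.

Let $\p\notin S$ and $\p\mid G$. Put $w^*(k)=N(k)/w(k)$, which lies in $R[k]$.
Multiplication by $w^*(k)$ on the free module $R_\p$ is the adjugate of
multiplication by $w(k)$. Now $w(k)$ is primitive at $\p$ exactly when the
latter map has rank at least $n-1$ modulo $\p$, that is, when
$w^*(k)\notin\p R_\p$. This condition depends only on $k$ modulo $\p$.

Fix a class modulo $\p$ on which it holds. Choose an $\OO_\p$-linear map
$\ell:R_\p\to\OO_\p$ such that $\ell(w^*(k))$ is a unit on this class. Write
\[
G\theta-P(k)=w(k)z(k),\qquad \theta=\nu_\p+w(k)\gamma,
\]
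with $z\in R[k]$ and $\gamma\in R_\p$. Then
$G\nu_\p-P(k)=w(k)(z(k)-G\gamma)$. Multiplying by $w^*(k)$ and applying $\ell$,
we find
\[
\frac{G\nu_\p-P(k)}{N(k)}=\frac{\ell(z(k))-G\ell(\gamma)}{\ell(w^*(k))}.
\]
Hence
\[
\Phi_\p(k)=\psi_\p\Big(\frac{g\,\ell(z(k))}{G\,\ell(w^*(k))}\Big),
\]
and this depends only on $k$ modulo $G\OO_\p$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{corput}]
By Minkowski's theorem, for $1\leq i\leq r$ there is a nonzero $\pi_i\in\q_i$
with $|\pi_i|\ll\N\q_i^{1/d}\leq K/T^2$. The ideal $(\pi_i)\q_i^{-1}$ has
bounded norm. Write $\partial_v\Theta(k)=\Theta(k+v)\overline{\Theta(k)}$ and
$\Phi=\prod_{\p\mid\q_0}\Phi_\p$. All averages over $k$ are over
$\mathcal{B}(K)$.

Let $|\Theta|\leq1$. A shift of $k$ by $j\pi_1$ with $1\leq j\leq T$ preserves
$\Theta_1$ and changes the average of a bounded function by $O(1/T)$. So
\[
\Big|\Av_k\Theta_1(k)\Theta(k)\Big|
\leq\Av_k\Big|\Av_j\Theta(k+j\pi_1)\Big|+O(1/T),
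\]
and the Cauchy--Schwarz inequality gives
\[
\Big|\Av_k\Theta_1(k)\Theta(k)\Big|^2\ll\frac1T
+\max_{0<|j|<T}\Big|\Av_k\partial_{j\pi_1}\Theta(k)\Big| .
\]
Differencing preserves the periods of $\Theta_2,\dots,\Theta_r$. Repeating this
step $r$ times, we see that it suffices to prove
\begin{equation}\label{differenced}
\Av_k\Xi(k)\ll X^\varepsilon/T,\qquad
\Xi=\partial_{v_1}\cdots\partial_{v_r}\Phi,
\end{equation}
whenever $v_i=j_i\pi_i$ with integers $0<|j_i|<T$.

Let $\p\mid\q_0$ and $\p\nmid v_1\cdots v_r$. Let $p$ be the residue
characteristic, so that $p>n^2\geq r$ by the choice of $\Delta$. Outside $O(1)$
classes, $\partial_{v_1}\cdots\partial_{v_r}\Phi_\p(k)=\lambda(\phi(k))$, where
\[
\phi(k)=\sum_{J\subset\{1,\dots,r\}}
\frac{(-1)^{r-|J|}}{k-k_0+\sum_{i\in J}v_i}.
\]
The residues of $\phi$ are the coefficients of $\prod_i([v_i]-[0])$ in the group
algebra of the additive group $\OO/\p$ over $\mathbb{F}_p$. This algebra is
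$\mathbb{F}_p[x_1,\dots,x_s]/(x_1^p,\dots,x_s^p)$, where $\N\p=p^s$, and the term
of lowest degree of each $[v_i]-[0]$ is a nonzero linear form. A product of
$r<p$ such elements is nonzero. So $\phi$ has a simple pole in $\OO/\p$, and so
does $\phi$ plus any linear polynomial. By Lemma \ref{weil}, all normalized
Fourier coefficients of $\partial_{v_1}\cdots\partial_{v_r}\Phi_\p$ are
$O(\N\p^{-1/2})$.

The remaining primes $\p\mid\q_0$ have product of norm $O(T^{rd})$, because
$\q_0$ is prime to $\q_1\cdots\q_r$. Put $Q=\N\q_0^{1/d}$. By the Chinese
remainder theorem,
\[
\Xi(k)=\sum_{y\in\q_0^{-1}\fd^{-1}/\fd^{-1}}\widehat\Xi(y)\psi(yk),\qquad
\widehat\Xi(y)\ll X^\varepsilon T^{rd/2}Q^{-d/2}.
\]
In coordinates dual to the integral basis, the points $y$ lie in
$(\mathbb{R}/\mathbb{Z})^d$ and are $\gg1/Q$ apart. Summing geometric series, we
get
\[
\sum_y\Big|\Av_k\psi(yk)\Big|\ll\sum_y\prod_{i=1}^d\min\Big(1,\frac1{K\|y_i\|}\Big)
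\ll X^\varepsilon\Big(1+\frac QK\Big)^d .
\]
Therefore
\[
\Av_k\Xi(k)\ll X^\varepsilon T^{rd/2}\big(Q^{-d/2}+Q^{d/2}K^{-d}\big),
\]
and \eqref{differenced} follows from the hypothesis on $\N\q_0$.
\end{proof}

\end{document}
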